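# Weakly contracting Iterated Function Systems: dimensions of invariant measures and attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study iterated function systems (IFS) which act affinely in the horizontal direction and rotate the vertical coordinate. For analytic systems with non-vanishing slopes and linear parts of zero entropy, we prove that the invariant measure has dimension $1+\min\{1,h/\chi\}$, where $h$ is the random walk entropy and $\chi$ the contraction rate. No separation or Diophantine condition is needed, and constant coefficients give the recent exact overlaps theorem. We also solve the two weakly contracting IFS of Życzkowski and Łoziński. For every irrational rotation their invariant measures have dimensions $1+\ln2$ and $4/3$. The conjectured dimension of the cross-sections of their attractors is false, and we determine the correct one.

*Keywords:* iterated function systems, exact overlaps, Hausdorff dimension

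## I. Introduction

An iterated function system moves a point by applying, at every step, a map drawn at random from a finite list. When the maps contract, at least on average, the process has a single invariant measure, which is often fractal [2,3]. Less is known when one direction is not contracted at all.

Such systems were put forward by Życzkowski and Łoziński in their paper on the Euroattractor [1]. They act on the unit square, with $y$ taken modulo one:

$$\mathcal F_a:\quad f_1(x,y)=(a(y)x,\;y),\quad f_2(x,y)=(a(y)(x-1)+1,\;y+\delta),\quad p_1=p_2=\tfrac12. \tag{1.1}$$

The choices $a(y)=y$ and $a(y)=\frac12\sin^2\pi y$ give the systems called $\mathcal F_3$ and $\mathcal F_4$ there. For $\delta=0$, each height with $0<a(y)<1/2$ carries a Cantor set of dimension

$$D(y)=-\ln2/\ln a(y). \tag{1.2}$$

On numerical evidence, [1] suggests that the invariant measure is unique for small irrational $\delta$. It also conjectures that (1.2) gives the dimension of the cross-section of its support in the limit $\delta\to0$.

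The main obstacle is that the images of the maps may overlap. For constant $a$ one meets the Bernoulli convolutions, which can be singular in spite of the overlaps [4]. Hochman [5] found the dimension of self-similar measures under exponential separation, and hence for typical members of non-degenerate analytic families. In 2026 OpenAI [6] and Kittle and Kogler [7] removed this assumption: every self-similar measure on the line has dimension $\min\{1,h/\chi\}$. An extension to $\mathbb R^d$, for linear parts of zero entropy, is reported in [7]. Skew products over expanding circle maps were treated in [8,9]. These results do not cover variable coefficients driven by a rotation.

We extend the theorem of [6,7] to such systems (Theorem 1). The self-similar object is now a random curve, which in general lives in an infinite-dimensional space, and the contraction may depend on the height. We then settle the questions of [1] (Theorems 2 and 3). In particular, the attractor of $\mathcal F_3$ has Hausdorff dimension two and area zero.

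Section II defines the systems and their invariant measure. Section III expresses its dimension through the information carried by the random curve, and Section IV compares this information with the random walk entropy. Section V deals with the systems (1.1). Two technical statements are proved in the appendices.

## II. Iterated Function Systems over a rotation

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\Omega=[0,1]\times\mathbb T$. Consider $k$ maps of $\Omega$ into itself,

$$f_i(x,y)=(a_i(y)x+b_i(y),\;y+\delta_i),$$

chosen with constant probabilities $p_i>0$. Necessarily $|a_i|\le1$. We call the IFS *weakly contracting* if

a) the $a_i,b_i$ are $C^\infty$ outside a finite set $E$, and each of their derivatives is bounded;

b) the rate $\chi=-\sum_ip_i\int\ln|a_i|\,dy$ is finite and positive;

c) at least one $\delta_i$ is irrational.

Measures evolve under the operator $M\nu=\sum p_i(f_i)_*\nu$. A measure $\nu$ has *dimension* $d$ if $\ln\nu(B(x,r))/\ln r\to d$ as $r\to0$ for $\nu$-almost every $x$. Shannon entropy and mutual information are denoted by $H$ and $I$.

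Let $\xi=(y,\omega)$, where $y$ is uniform on $\mathbb T$ and $\omega_1,\omega_2,\dots$ are independent letters with law $p$. The map $T\xi=(y-\delta_{\omega_1},\omega_2\omega_3\dots)$ preserves the law of $\xi$. It is ergodic by c) and the random ergodic theorem [10]. Put $\theta_n=\delta_{\omega_1}+\dots+\delta_{\omega_n}$ and $y_n=y-\theta_n$. Then

$$f_{\omega_1}\circ\dots\circ f_{\omega_n}(x,y_n)=(A_nx+B_n,\;y),\qquad A_n=\prod_{t\le n}a_{\omega_t}(y_t),\quad B_n=\sum_{t\le n}A_{t-1}b_{\omega_t}(y_t).$$

Almost surely $n^{-1}\ln|A_n|\to-\chi$. Define $X=\limsup B_n$, so that $|X-B_n|\le|A_n|$ everywhere. Let $\mu$ be the law of $(X,y)$, and $\mu_y$ the law of $X$ given $y$.

**Proposition 1.** *The measure $\mu$ is the only invariant probability measure. It is either singular or absolutely continuous. If some difference $\delta_i-\delta_j$ is irrational, then $M^n\nu\to\mu$ weakly for every probability measure $\nu$.*

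*Proof.* Invariance follows from $X=A_1\,X\circ T+B_1$. At each step the $l$-th Fourier coefficient of the vertical marginal is multiplied by $\sum p_je^{2\pi il\delta_j}$. For $l\ne0$ this number differs from one, and its modulus is less than one if some difference is irrational. So the marginal of $M^n\nu$ tends to Lebesgue measure, both for invariant $\nu$ and, under the last hypothesis, for all $\nu$.

The last $m$ maps applied determine $x$ up to $|A_m|$, and $A_m,B_m$ are piecewise continuous in $y$. Hence for a $1$-Lipschitz function $F$,

$$\limsup_n\Big|\int F\,dM^n\nu-\mathbb EF(B_m,y)\Big|\le\mathbb E|A_m|.$$

Letting $m\to\infty$ gives $M^n\nu\to\mu$.

The operator $M$ preserves absolute continuity, so the absolutely continuous part of $\mu$ satisfies $M\mu_{ac}\le\mu_{ac}$. The masses agree, so $\mu_{ac}$ is invariant and is a multiple of $\mu$. ∎

The curve $y\mapsto X(y,\omega)$ may have a dense set of jumps. Nevertheless it has a Taylor expansion at typical points, as shown in Appendix A. We write $\partial=\partial/\partial y$.

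**Lemma 1.** *For each $j\ge0$ and $\varepsilon>0$, almost surely $\partial^jA_n=O(e^{-n(\chi-\varepsilon)})$, the limit $X_j=\lim\partial^jB_n$ exists, and*

$$X_j=\partial^jB_n+\sum_{l\le j}\binom jl\,\partial^{j-l}A_n\cdot X_l\circ T^n. \tag{2.1}$$

*Moreover, as $z\to0$,*

$$X(y+z,\omega)=\sum_{l\le j}X_l\frac{z^l}{l!}+O(|z|^{j+1}),\qquad X_1(y+z,\omega)=\sum_{l\le j}X_{l+1}\frac{z^l}{l!}+O(|z|^{j+1}). \tag{2.2}$$

*The first estimate holds almost surely, the second in probability.*

## III. Dimension and absolute continuity

Put $\eta_j=(y,X_0,\dots,X_{j-1})$ and

$$h_j=H(\omega_1)-H(\omega_1\mid\eta_{j+1}),\qquad h_{-1}=0.$$

The number $h_0$ is the projection entropy of Feng and Hu [11]. The $h_j$ increase to

$$h_*=H(\omega_1)-H(\omega_1\mid y,X_0,X_1,\dots).$$

The system (2.1) is triangular with diagonal $A_n\neq0$. Once $\omega_1,\dots,\omega_n$ are known, $\eta_j$ and $\eta_j\circ T^n$ therefore determine each other. These letters are independent of $T^n\xi$, so the chain rule gives

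$$I(\omega_1\dots\omega_n;\,X_0,\dots,X_j\mid y)=nh_j. \tag{3.1}$$

**Proposition 2.** *Almost every $\mu_y$ has dimension $d=\min\{1,h_*/\chi\}$, and $\mu$ has dimension $1+d$. If $h_*>\chi$, then $\mu$ is absolutely continuous.*

We need three lemmas. The first follows the method of [11]. Let $m_j(\xi,r)$ be the mass of the interval $B(X_j(\xi),r)$ under the conditional law of $X_j$ given $\eta_j(\xi)$.

**Lemma 2.** *Almost surely $\liminf_{r\to0}\ln m_j/\ln r\ge(h_j-h_{j-1})/\chi$. For $j=0$ the limit exists and equals $h_0/\chi$.*

*Proof.* Let $e^{-g_r(\xi)}$ be the conditional probability of the letter $\omega_1(\xi)$, given $\eta_j(\xi)$ and the event $X_j\in B(X_j(\xi),r)$. By (2.1),

$$m_j(\xi,r)\,e^{-g_r(\xi)}=\mathbb P(\omega_1\mid\eta_j)\;m_j(T\xi,r/|A_1|).$$

Iterating from $r=|A_n|$ gives

$$-\ln m_j(\xi,|A_n|)=\sum_{t<n}\big[-\ln\mathbb P(\omega_1\mid\eta_j)-g_{|A_{n-t}|}\big]\circ T^t-\ln m_j(T^n\xi,1).$$

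By differentiation of measures, $g_r\to-\ln\mathbb P(\omega_1\mid\eta_{j+1})$. The covering lemma for intervals gives $\mathbb P(\sup_rg_r>u)\le2ke^{-u}$.

Maker's theorem [12] states that $n^{-1}\sum_{t<n}F_{n-t}\circ T^t\to\mathbb EF$ almost surely if $F_n\to F$ almost surely and $\sup|F_n|$ is integrable. Hence the sum above is $n(h_j-h_{j-1})+o(n)$. The last term is non-negative, and vanishes for $j=0$. Since $|A_n|=e^{-n\chi+o(n)}$, the lemma follows. ∎

**Lemma 3.** *For all $j\geq 1$, $\;h_{j+1}-h_j\le(j+1)(h_1-h_0)$.*

*Proof.* Let $[u]_r$ label the interval containing $u$ in a grid of mesh $r$, with one common label for all $|u|>1/r$. There are $O(r^{-2})$ labels. Suppose that for each $\varepsilon>0$, with probability tending to one, $u$ lies within $r^{1-\varepsilon}$ of a function of $\eta$. Then Fano's inequality gives $H([u]_r\mid\eta)=o(|\ln r|)$.

Take $n=\lceil|\ln r|/\chi\rceil$. By Lemma 1, this remark applies to $X$ and $X_1$ with $\eta=(y,\omega_1,\dots,\omega_n)$. So (3.1) gives $H([X]_r,[X_1]_r\mid y)\le nh_1+o(n)$. Lemma 2 and Fatou's lemma give $H([X]_r\mid y)\ge nh_0-o(n)$. Therefore

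$$H([X_1]_r\mid y,[X]_r)\le\big((h_1-h_0)/\chi+o(1)\big)|\ln r|.$$

Apply this with $r=z^{j+1}$ at the point $(y+z,\omega)$, which has the same law as $\xi$. By (2.2), $\eta_{j+1}$ determines $X(y+z,\omega)$ up to $O(r)$. Together with $[X_1(y+z,\omega)]_r$, it determines $X_{j+1}$ up to $O(z)$ in probability. Thus

$$H([X_{j+1}]_z\mid\eta_{j+1})\le\big((j+1)(h_1-h_0)/\chi+o(1)\big)|\ln z|.$$

By Lemma 2 and Fatou's lemma, the left side is at least $((h_{j+1}-h_j)/\chi-o(1))|\ln z|$. ∎

The next lemma is an elementary case of the principle that a planar measure carried by two transversal families of curves is absolutely continuous [13,14].

**Lemma 4.** *If $X_1$ is not almost surely a function of $(X,y)$, then $\mu$ is absolutely continuous.*

*Proof.* There are $u$ and $\kappa>0$ such that the images of the events $\{X_1<u\}$ and $\{X_1>u+3\kappa\}$ under $(X,y)$ are not mutually singular. Let $G^-$ and $G^+$ be the parts of these events on which

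$$|X(y+z,\omega)-X-zX_1|\le\kappa|z|\quad\text{for all }|z|\le1/m.$$

By (2.2), for large $m$ their image measures still have a common part $\sigma\ne0$.

Fix $\omega,\omega'$. Consider the heights $y$ for which $(y,\omega)\in G^-$, $(y,\omega')\in G^+$ and $|X(y,\omega)-X(y,\omega')|\le r$. If two of them differ by $|z|\le1/m$, then $\kappa|z|\le2r$. So they form a set of measure at most $2mr/\kappa$. By Fubini's theorem,

$$\int(\sigma_y\times\sigma_y)\{|x-x'|\le r\}\,dy\le2mr/\kappa.$$

The functions $r^{-1}\sigma_y(B(x,r/2))$ are thus bounded in $L^2$, and $\sigma$ has a density. Proposition 1 completes the proof. ∎

*Proof of Proposition 2.* By Lemma 2, almost every $\mu_y$ has dimension $d=h_0/\chi\le1$. If $\mu$ is absolutely continuous, then $\chi=h_0\le h_*$. Otherwise $h_1=h_0$ by Lemma 4, and $h_*=h_0\le\chi$ by Lemma 3. This proves the formula for $d$ and the last assertion.

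Restrict $\mu$ to a set on which $\mu_y(B(x,r))\le r^{d-\varepsilon}$ for all $r\le r_0$. The restriction gives mass $O(r^{1+d-\varepsilon})$ to discs of radius $r$. By the density theorem, the lower local dimension of $\mu$ is at least $1+d$.

Conversely, let $\sigma_y$ be the image of the event that $|X(y+z,\omega)-X|\le m|z|$ for all $|z|\le1/m$. These events exhaust the probability space up to a null set. For small $r$,

$$\mu\big(B((x,y),(m+2)r)\big)\ge2r\,\sigma_y(B(x,r)).$$

Since $\sigma_y\le\mu_y$, the right side is $r^{1+d+o(1)}$ for $\sigma_y$-almost every $x$. ∎

## IV. Overlapping IFS

Define the random walk entropy of the system, and that of its linear part, by

$$h=\lim_n\tfrac1nH(f_{\omega_1}\circ\dots\circ f_{\omega_n}),\qquad h_{\rm lin}=\lim_n\tfrac1nH\big(A_n(\cdot,\omega),\theta_n\big).$$

Both limits exist by subadditivity. If different words of equal length always give different maps, then $h=H(\omega_1)$.

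**Theorem 1.** *Consider a weakly contracting IFS whose coefficients are real-analytic on $\mathbb T$, with no $a_i$ having a zero on $\mathbb T$. Then*

$$\min\{1,(h-h_{\rm lin})/\chi\}\;\le\;\dim\mu-1\;\le\;\min\{1,h/\chi\}.$$

*In particular, if $h_{\rm lin}=0$, then $\dim\mu=1+\min\{1,h/\chi\}$.*

We have $h_{\rm lin}=0$ whenever $(A_n,\theta_n)$ depends only on the numbers of occurrences of the letters. This covers constant $a_i$ with arbitrary analytic $b_i$. It also covers $a_i(y)=r_ia(y)$ with a common rotation $\delta$. If the $b_i$ are constant as well as the $a_i$, and $\delta_i=\delta$, then $\mu$ is the product of an arbitrary self-similar measure with Lebesgue measure. This case is the theorem of [6,7].

The plan of the proof comes from [6,7], with antecedents in [15]. It combines uniform non-saturation, the gain produced by two-point laws, and the small entropy of a sum of independent copies. The key inequality of [6,7] concerns real variables, while we need one that is independent of the dimension. We obtain it by replacing grids with Gaussian noise.

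Let $Z$ be white noise on $\mathbb T$. For a bounded random vector $Y$ in $L^2(\mathbb T)$, put

$$I_Y(t)=I(Y;Y+e^{-t}Z),\qquad v_Y(t)=e^{2t}\,\mathbb E\big\|Y-\mathbb E[Y\mid Y+e^{-t}Z]\big\|^2.$$

We use the following standard facts.

* $I_Y'=v_Y$. This is the I-MMSE formula of Guo, Shamai and Verdú [16]. In particular $I_Y(t)\le\frac12e^{2t}\mathbb E\|Y-\mathbb EY\|^2$.
* The function $v_Y$ is concave in the law of $Y$ and invariant under isometries. The function $e^{-2t}v_Y(t)$ is non-increasing.
* Increasing the noise amplitude pointwise on $\mathbb T$ loses information.
* For finite-valued $\zeta$, $I(\zeta;Y+e^{-t}Z)\to I(\zeta;Y)$ as $t\to\infty$.

For finite-valued $W$ independent of $Y$, the chain rule gives

$$J(t):=I(W;W+Y+e^{-t}Z)=I_{W+Y}(t)-I_Y(t). \tag{4.1}$$

The following inequality is proved in Appendix B.

**Proposition 3.** *Suppose that for some $\beta<1$ and $C$,*

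$$I_Y(t+u)-I_Y(t)\le\beta u+C\qquad(t\in\mathbb R,\ u\ge0). \tag{4.2}$$

*Then there are constants $u_0$ and $C_m$, $m\geq2$, with the following property. For every $t_0$ and every finite-valued $W$ independent of $Y$, with independent copies $W_1,\dots,W_m$,*

$$H(W)\le I_W(t_0+1)+\tfrac1mH(W_1+\dots+W_m)+C_m\big(1+J(\infty)-J(t_0-u_0)\big).$$

*Proof of Theorem 1.* The functions $n^{-1}\ln|A_n(\cdot,\omega)|$ are equi-Lipschitz in a complex strip around $\mathbb T$. So almost surely they converge to $-\chi$ uniformly on $\mathbb T$, and the curve $Y=X(\cdot,\omega)$ is analytic. Its Taylor series at a point determines it, whence $h_*=I(\omega_1;Y)$.

Let $w=\omega_1\dots\omega_n$. Then

$$Y=B_n+A_n\,Y'(\cdot-\theta_n), \tag{4.3}$$

where $Y'$ is a copy of $Y$ independent of $w$. As in (3.1), $I(w;Y)=nh_*$, and (4.3) gives $h_*\le h$. By Proposition 2, it remains to show that $h_*<\chi$ implies $h\le h_*+h_{\rm lin}$.

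*Non-saturation.* Fix a small $\varepsilon>0$. Let $u=n(\chi-\varepsilon)$ and $q=\mathbb P(\max|A_n|\le e^{-u})$, so that $q\to1$ as $n\to\infty$. Condition on $w$ and divide (4.3) by $A_n$. Since $|A_n|\le1$ always,

$$I_Y(t+u)\le nh_*+qI_Y(t)+(1-q)I_Y(t+u).$$

Thus $I_Y(t+u)-I_Y(t)\le nh_*/q$ for every $t$. For one sufficiently large $n$ this gives (4.2), with $\beta=h_*/(q(\chi-\varepsilon))<1$.

*Fine scales carry little information about $w$.* Now let $\varepsilon>0$ be arbitrary, and put $F=Y+e^{-(\chi+\varepsilon)n}Z$. With probability tending to one, $\min|A_l|\ge e^{-(\chi+\varepsilon/2)n}$ for all $l\le n$. Given a prefix of length $l$ with this property, $F$ shows the remaining curve with noise amplitude at most $e^{-\varepsilon n/2}$. The chain rule yields

$$I(w;F)\ge n(1-o(1))\,I(\omega_1;Y+e^{-\varepsilon n/2}Z)=nh_*-o(n).$$

Hence $I(w;Y\mid F)=o(n)$.

Fix $\ell$ and take $n=N\ell$. Let $\Lambda$ list the linear parts and rotations of the $N$ consecutive blocks of $w$ of length $\ell$. Since $\Lambda$ is a function of $w$,

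$$I(w;Y\mid\Lambda)-I(w;F\mid\Lambda)=I(w;Y\mid F,\Lambda)\le I(w;Y\mid F)=o(n). \tag{4.4}$$

Given $\Lambda$, the curve $Y$ is equivalent to $W+Y'$, where $W=(B_n/A_n)(\cdot+\theta_n)$. Let $J_\Lambda$ be the function (4.1) for $Y'$ and the conditional law of $W$. Then $J_\Lambda(\infty)\le n\ln k$ and

$$\mathbb EJ_\Lambda(\infty)=I(w;Y\mid\Lambda)\le nh_*.$$

With probability tending to one, $\max|A_n|\le e^{-(\chi-\varepsilon)n}$. For such $\Lambda$, the observation $F$ is a degraded version of $W+Y'+e^{-2\varepsilon n}Z$. So (4.4) gives

$$\mathbb E\big[J_\Lambda(\infty)-J_\Lambda(2\varepsilon n)\big]=o(n).$$

*Conclusion.* Given $\Lambda$, the vector $W$ is a sum of $N$ independent vectors, each taking at most $k^\ell$ values. The sum of $m$ copies of $W$ therefore has entropy at most $Nk^\ell\ln(m+1)$.

Apply Proposition 3 to each conditional law, with $t_0=2\varepsilon n+u_0$. By (4.1) and (4.2),

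$$I_W(t_0+1)\le I_{W+Y'}(t_0+1)\le J_\Lambda(\infty)+2\varepsilon n+O(1).$$

Averaging over $\Lambda$, we get

$$H(W\mid\Lambda)\le nh_*+2\varepsilon n+Nk^\ell\,\frac{\ln(m+1)}m+o(n).$$

The pair $(\Lambda,W)$ determines the composed map, and $H(\Lambda)=N\,H(A_\ell,\theta_\ell)$. Divide by $n$ and let $n\to\infty$. Then let $\varepsilon\to0$, $m\to\infty$ and $\ell\to\infty$, in this order. The result is $h\le h_*+h_{\rm lin}$. ∎

## V. The systems $\mathcal F_3$ and $\mathcal F_4$

Theorem 1 does not apply to these two systems, because their slopes vanish. The zeros, however, allow us to compute $h_*$ directly. Let $\delta$ be irrational, and assume one of the following.

(i) $a(y)=y$ on $[0,1)$.

(ii) The function $a:\mathbb T\to[0,1]$ extends holomorphically to a strip around the real axis and has zeros there. One of the zeros closest to the axis, $\zeta$, satisfies $|a(\zeta+\delta)|\notin\{0,1\}$.

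The last requirement excludes only finitely many $\delta$ modulo one, since $|a(\zeta+\delta)|^2$ is a non-constant analytic function of $\delta$. For $\mathcal F_4$, with $\zeta=0$, it excludes no irrational $\delta$.

### A. The invariant measure

**Theorem 2.** *Under (i) or (ii), the system $\mathcal F_a$ has a unique invariant measure $\mu$, and this measure is attracting. With $\chi=-\int\ln a\,dy$,*

$$\dim\mu=1+\min\{1,\ln2/\chi\}.$$

*The measure is absolutely continuous if and only if $\chi<\ln2$. In particular, for every irrational $\delta$, $\dim\mu=1+\ln2$ for $\mathcal F_3$ and $\dim\mu=4/3$ for $\mathcal F_4$.*

*Proof.* The first assertion is Proposition 1. Write $\omega=1^{n_0}2\,1^{n_1}2\dots$, and let $u_l\in[0,1)$ represent $y-l\delta$. Then

$$X=a(u_0)^{n_0}\Big[1-a(u_1)+a(u_1)\,a(u_1)^{n_1}\big[1-a(u_2)+\cdots\big]\Big]. \tag{5.1}$$

Replace every $a(u_l)$ by $a(u_l+z)$, using the holomorphic extension of $a$. In case (i), put $\zeta=0$ and $\Gamma=[-1,0]$. In case (ii), take $0\le\operatorname{Re}\zeta<1$ and $\Gamma=\{|\operatorname{Re}z|\le1,\ |\operatorname{Im}z|\le|\operatorname{Im}\zeta|\}$. In both cases

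$$\int_0^1\ln|a(u+z)|\,du<0\qquad(z\in\Gamma). \tag{5.2}$$

In case (i) this holds because $|u+z|\le1$. In case (ii) the integral depends only on $\operatorname{Im}z$. It is continuous and even in this variable, and by Jensen's formula it is affine in the zero-free strip. So it equals $-\chi$ throughout $\Gamma$.

For $z_0\in\Gamma$, choose $\tau>0$ with $\int\ln(|a(u+z_0)|+\tau)\,du<0$. By the ergodic theorem, almost surely the products in (5.1) decay exponentially, uniformly on a disc around $z_0$. Finitely many such discs cover $\Gamma$. So (5.1) defines a holomorphic function near $\Gamma$, with Taylor coefficients $X_j/j!$ at $0$.

At the point $z=\zeta-u_1\in\Gamma$ the factor $a(u_1+z)$ vanishes. The value of the function there is $(u_0-u_1)^{n_0}$ in case (i), and $a(\zeta+\delta)^{n_0}$ in case (ii). The modulus of the base is neither zero nor one. Hence $y,X_0,X_1,\dots$ determine $n_0$, and with it $\omega_1$.

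Thus $h_*=\ln2$. Proposition 2 gives the dimension, and decides absolute continuity unless $\chi=\ln2$. For $\mathcal F_3$ and $\mathcal F_4$ we have $\chi=1$ and $\chi=3\ln2$, respectively.

Suppose that $\chi=\ln2$ and that $\mu$ has a density $\rho$. Then $h_0=\ln2$, so the images of $\mu$ under $f_1$ and $f_2$ are mutually singular. The function $\phi=\ln\rho(X,y)$ therefore satisfies $\phi=\phi\circ T^n-\ln(2^nA_n)$. For real $\lambda$, put $\psi(y)=\mathbb E[e^{i\lambda\phi}\mid y]$. Then

$$\big|\mathbb E[e^{i\lambda\phi}\mid y,\omega_1,\dots,\omega_n]\big|=|\psi(y_n)|.$$

The left side tends to one and $y_n$ is uniform, so $|\psi|=1$ almost everywhere. As $\lambda$ is arbitrary, $\phi$ depends only on $y$. On the event $\omega_1=1$ we have $y_1=y$, which forces $a\equiv1/2$. This is a contradiction. ∎

As an example, take $a(y)=\lambda+\varepsilon\cos2\pi y$ with $\varepsilon\ne0$ and values in $(1/2,1)$. Then $\mu$ is absolutely continuous for all irrational $\delta$ with finitely many exceptions. This includes the case where $1/\lambda$ is a Pisot number, for which the measure at $\varepsilon=0$ is singular [4].

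### B. Cross-sections of the attractor

Now assume (i), or (ii) with $\zeta$ real. Let $K_y$ be the cross-section of the support of $\mu$ at height $y$. The function

$$P(t)=\int_0^1\ln\frac{a(y)^t}{1-a(y)^t}\,dy\qquad(t>0)$$

decreases continuously from $+\infty$ to $-\infty$. Denote its zero by $s$.

Call a height $y$ *regular* if two conditions hold. The points $u_l$ avoid the discontinuities of $a$ and the points where $a\in\{0,1\}$. The averages of $\ln a(u_l)$ and $\ln(1-a(u_l))$ converge to the corresponding integrals. Almost every height is regular.

**Theorem 3.** *For every regular $y$, $\dim_HK_y=\min\{1,s\}$. If $s>1$, almost every $K_y$ has positive length. For $\mathcal F_3$ we have $s=1$, and the support of $\mu$ has Hausdorff dimension two and area zero.*

*Proof.* Let $y$ be regular. A long word contains either many letters $2$, or many letters $1$ read at one of the first few heights $u_l$. Hence $\max_\omega A_n(y,\omega)\to0$. Since $A_n$ and $B_n$ are continuous at $y$, it follows that $K_y$ is the set of all values $X(y,\omega)$.

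*Upper bound.* Sequences with finitely many letters $2$ contribute a countable set. The rest of $K_y$ is covered by the intervals corresponding to $(n_0,\dots,n_{L-1})$. The sum of the $t$-th powers of their lengths is

$$\prod_{l<L}\frac{a(u_{l+1})^t}{1-a(u_l)^t}=e^{L(P(t)+o(1))}.$$

Here we used regularity, and the fact that $\ln[(1-a^t)/(1-a)]$ is Riemann integrable. So $\dim_HK_y\le s$.

*Lower bound for almost every height.* Let $0<t<s$. Choose $N$ so large that

$$P_N=\int\ln\Big(a^t\sum_{n=0}^Na^{nt}\Big)dy>0.$$

For probabilities $q_0(y),\dots,q_N(y)$, put $\bar n=\sum nq_n$ and $\chi_q=-\int(1+\bar n)\ln a\,dy$. If $q_n$ is proportional to $a^{nt}$, then $\int H(q)\,dy-t\chi_q=P_N$. By uniform approximation, there are step functions $q_n$ with values in $Q^{-1}\mathbb Z$, for some integer $Q$, such that

$$\int H(q)\,dy>t\chi_q.$$

Choose step functions $n(i,y)$, $1\le i\le Q$, of which exactly $Qq_n(y)$ equal $n$ at the height $y$. The $Q$ equiprobable maps

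$$(x,y)\mapsto f_1^{\,n(i,y+\delta)}\big(f_2(x,y)\big)$$

form a weakly contracting IFS with rate $\chi_q$. Its fibre measures $\nu_y$ are laws of (5.1), so they are carried by $K_y$.

The set $\Gamma$ is now real and $|a(u+z)|\le1$ on it. So (5.2) remains true with the weight $1+\bar n(u)$ under the integral. As in Theorem 2, the Taylor coefficients determine $n_0$, and hence this IFS has $h_*\ge\int H(q)\,dy$. For $t<1$, Proposition 2 gives $\dim\nu_y>t$ for almost every $y$. If $s>1$, we may take $t=1$, and then $\nu_y$ is absolutely continuous.

*Lower bound for every regular height.* Keep $t<\min\{1,s\}$ and fix $\varepsilon>0$. For small $r$, put $L=\lceil(1+\varepsilon)|\ln r|/\chi_q\rceil$. Outside a set of heights of measure $\varepsilon$, the auxiliary system satisfies

$$\nu_y(B(X,3r))\le r^t,\qquad r^{1+2\varepsilon}<A_L<r$$

with conditional probability at least $1/2$. A maximal $3r$-separated set of such points $X$ has at least $R=\lceil r^{-t}/2\rceil$ elements. This gives $R$ words $(n_0,\dots,n_{L-1})$ whose intervals are longer than $r^{1+2\varepsilon}$ and more than $r$ apart. These conditions are open in $y$ away from finitely many points. So such words exist at every height in a finite union of arcs $U$ with $|U|>1-2\varepsilon$.

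For a regular $y$, build a subset of $K_y$ in stages. At stage $i$, use $R$ such words if $u_{iL}\in U$, and the single word $(0,\dots,0)$ otherwise. The first case has frequency $|U|$. For each $G>0$, regularity and equidistribution show that the averages of $(-\ln a(u_l)-G)_+$ converge to their integral. So the stages of the second kind contribute at most $iL\gamma(\varepsilon)$ to the negative logarithm of the length after $i$ stages, for large $i$. Here $\gamma(\varepsilon)$ does not depend on $L$ and tends to zero with $\varepsilon$.

After $i$ stages there are thus $R^{i(|U|+o(1))}$ intervals. Their mutual distances are at least $ce^{-i\Theta}$, with $c>0$ and $\Theta=(1+2\varepsilon)|\ln r|+L\gamma(\varepsilon)$. Give them equal masses. The mass distribution principle [17] yields

$$\dim_HK_y\ge(1-2\varepsilon)\ln R/\Theta.$$

Letting $r\to0$ and then $\varepsilon\to0$, we obtain $\dim_HK_y\ge t$.

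*The system $\mathcal F_3$.* Here $P(1)=\int\ln\frac y{1-y}\,dy=0$, so $s=1$. Almost every section has dimension one, so the support has dimension two by the slicing inequality [17].

Let $m(y)$ be the length of $K_y$. Splitting according to the first letter gives $(1-u_0)\,m(y)\le u_1\,m(y-\delta)$. If $m>0$ on a set of positive measure, then $m>0$ almost everywhere by ergodicity. In that case $F(y)=\ln u_1-\ln(1-u_0)$ satisfies

$$F(y)-\ln m(y)+\ln m(y-\delta)\ge0.$$

Since $\int F=0$, the Birkhoff averages of this non-negative function tend to zero in measure. So it vanishes almost everywhere. The sums

$$S_n(y)=\sum_{l<n}F(y-l\delta)=\ln m(y)-\ln m(y-n\delta)$$

are therefore bounded in probability.

On the other hand, $S_n$ is increasing on each of $n+1$ arcs, with derivative at least $\sum_{l=1}^n1/u_l$. Since $\int du/u=\infty$, uniform equidistribution shows that this derivative exceeds $n\kappa_n$, where $\kappa_n\to\infty$. Hence the set $\{|S_n|\le G\}$ has measure at most $2G(n+1)/(n\kappa_n)$, which tends to zero. This contradiction shows that $m=0$ almost everywhere. ∎

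The dimension in Theorem 3 depends neither on $y$ nor on $\delta$. So the conjecture (1.2) fails for both systems, also in the limit $\delta\to0$. For $\mathcal F_4$ the correct value is the zero of $P$, which lies in $[1/3,1)$.

Figure 1 of [1] shows $\mathcal F_3$ with $\delta=\sqrt5/1000$ and marks the section at $y=1/3$. This $\delta$ is badly approximable. So $u_0,\dots,u_n$ are at distance at least $c/n$ from each other and from $0$, which controls the logarithmic singularities and makes the height regular. The marked section therefore has dimension $1$, rather than $\ln2/\ln3$. The same holds along the sequence $\delta=\sqrt5/n\to0$.

The picture is misleading because each finite stage of the construction of $K_y$ converges, as $\delta\to0$, to the corresponding stage of the Cantor set. The dimension is decided at much finer scales, where the orbit of $y$ has explored the whole circle.

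## VI. Closing Remarks

We have extended the dimension formula of [6,7] to analytic systems driven by an irrational rotation, under the condition $h_{\rm lin}=0$. We have also computed the dimensions of the invariant measures and of the regular cross-sections for the weakly contracting systems of [1].

For $h_{\rm lin}>0$, Theorem 1 gives only two bounds. Theorem 2 shows that the upper one is attained by the systems (1.1) satisfying (ii), but we have not proved this in general. It also remains open when $h>\chi$ implies absolute continuity. Our results do not concern the repelling systems of [1], in which the maps send part of the mass out of the square.

## Appendix A: Proof of Lemma 1

We may assume $\varepsilon<\chi$. Choose $\tau>0$ with $\sum p_i\int\ln(|a_i|+\tau)\,dy<-\chi+\varepsilon/2$. By the ergodic theorem, almost surely

$$\Pi_n=\prod_{t\le n}\big(|a_{\omega_t}(y_t)|+\tau\big)=O\big(e^{-n(\chi-\varepsilon/2)}\big).$$

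Each $y_t$ is uniform, so by the Borel–Cantelli lemma $\operatorname{dist}(y_t,E)\ge c(\xi)t^{-2}$ for all $t\geq1$.

Put $N=\lfloor|z|^{-1/3}\rfloor$. For small $z$ and $t\le N$, the segment from $y_t$ to $y_t+z$ avoids $E$, and $|a_{\omega_t}|\le|a_{\omega_t}(y_t)|+\tau$ on it. By the Leibniz rule, $|\partial^jA_n|\le C_jn^j\Pi_n$ between $y$ and $y+z$ for all $n\le N$. At the point $y$ this holds for all $n$. The bound on $\partial^jA_n$, the existence of $X_j$ and the relation (2.1) follow.

It also follows that every derivative of $B_N$ is bounded between $y$ and $y+z$, uniformly in $z$. Moreover, $\partial^jB_N(y)-X_j$ and $\partial^jA_N(y+z)$ are smaller than any power of $|z|$.

Apply Taylor's formula to $B_N$, and use $|X-B_N|\le|A_N|$ at $y+z$. This gives the first part of (2.2). For the second, apply Taylor's formula to $\partial B_N$, and use at $(y+z,\omega)$ the identity

$$X_1-\partial B_N=\partial A_N\cdot X\circ T^N+A_N\cdot X_1\circ T^N.$$

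The law of the last factor does not depend on $z$, so this difference is $O(|z|^{j+1})$ in probability. ∎

## Appendix B: Proof of Proposition 3

By concavity, $v_{W+Y}\ge\max\{v_W,v_Y\}$. In particular $J'=v_{W+Y}-v_Y\ge0$. By (4.2),

$$v_Y(t)\le e^2\int_{t-1}^tv_Y\le K:=e^2(1+C).$$

**1. Two-point laws.** Let $J_\Delta$ be the function (4.1) for the uniform law on $\{0,\Delta\}$, and write $\|\Delta\|=e^{-\tau}$. Let $\Sigma$ be the sum of $N$ independent vectors with this law, and put $u=\frac12\ln N$. Adding the summands one at a time and using data processing, as in [18], we get

$$I_{Y+\Sigma}(\tau)\le I_Y(\tau)+NJ_\Delta(\tau).$$

The binomial law has entropy $u+O(1)$. So $I_\Sigma(\tau)\ge u-O(1)$, while $I_\Sigma(\tau-u)\le1/8$. Since $v_{Y+\Sigma}\ge v_\Sigma$,

$$I_{Y+\Sigma}(\tau)\ge I_{Y+\Sigma}(\tau-u)+u-O(1)\ge I_Y(\tau-u)+u-O(1).$$

With (4.2) this gives $NJ_\Delta(\tau)\ge(1-\beta)u-O(1)$. Fix $N$ so that the right side is at least one. Since $J_\Delta(\tau-u_0)\le e^{-2u_0}/8$, we can choose $u_0>0$ such that

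$$J_\Delta(\tau)-J_\Delta(\tau-u_0)\ge\kappa:=1/(2N)\qquad\text{for all }\Delta\ne0. \tag{B.1}$$

**2. Pairs contained in $W$.** Let $W'$ be a conditionally independent copy of $W$ given $W+e^{-t}Z$. For $j\in\mathbb Z$, put

$$c_j(t)=\mathbb P\big(e^{-j-1}<\|W-W'\|\le e^{-j}\big),\qquad c_j=\sup_tc_j(t).$$

The pair $(W,W')$ is exchangeable, so the law of $W$ is the average of the uniform laws on $\{W,W'\}$. By concavity, $J'\ge\mathbb EJ'_{W-W'}$. Then (B.1) gives $\kappa c_j\le J(j+1)-J(j-u_0)$, and therefore

$$\sum_{j\ge t_0}c_j\le\frac{u_0+2}\kappa\big(J(\infty)-J(t_0-u_0)\big). \tag{B.2}$$

**3. Information left after the sum is known.** Let $\mathbf W=(W_1,\dots,W_m)$, $S=\sum W_i$ and $\mathbf O_t=\mathbf W+e^{-t}\mathbf Z$, with independent noises. The I-MMSE formula, applied conditionally on $S$, gives

$$m\big(H(W)-I_W(t_0+1)\big)=H(\mathbf W\mid\mathbf O_{t_0+1})\le H(S)+e^2\int_{t_0}^\infty\mathcal E(t)\,dt, \tag{B.3}$$

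where $\mathcal E(t)=e^{2t}\,\mathbb E\|\mathbf W-\mathbb E[\mathbf W\mid\mathbf O_{t+1},S]\|^2$. Clearly $\mathcal E(t)\le mv_W(t)$.

For a second bound, note that $\mathbf O_{t+1}$ is at least as informative as two observations at level $t$ with independent noises. Use the first of them to draw the copies $W_i'$ of step 2. The variables $D_i=e^t\|W_i-W_i'\|$ are independent and identically distributed, with $\mathbb ED_i^2=2v_W(t)$.

Form $m$ candidates for $\mathbf W$. The $i$-th has entries $W_l'$ for $l\ne i$, and the entry $S-\sum_{l\ne i}W_l'$ in place $i$. Let $d_i$ be its distance from $\mathbf W$, multiplied by $e^t$. Then

$$\max_{l\ne i}D_l\le d_i\le m\max_{l\ne i}D_l.$$

Use the second observation to select the most likely candidate. Suppose $d_i\ge2d_{\min}$ and $d_i>0$. Then candidate $i$ is preferred to the best one only if a centred Gaussian variable of standard deviation at most $3d_i/2$ exceeds $3d_i^2/8$. This has probability at most $e^{-d_i^2/32}$. Also, $d_{\min}$ is at most $m$ times the second largest $D_l$. With $C_m$ denoting constants that depend only on $m$ and $K$,

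$$\mathcal E(t)\le4\,\mathbb Ed_{\min}^2+\sum_i\mathbb E\,d_i^2e^{-d_i^2/32}\le C_m\Big(\mathbb E\min\{D_1,D_2\}^2+\mathbb E\,D_1^2e^{-D_1^2/32}\Big). \tag{B.4}$$

**4. Summation over scales.** If $v_W(t)>2K$, then $J'(t)\ge v_W(t)-K\ge v_W(t)/2$. So $\mathcal E(t)\le2mJ'(t)$, and these values of $t$ contribute at most $2m(J(\infty)-J(t_0))$ to the integral in (B.3).

If $v_W(t)\le2K$, put $x_j=e^{t-j}$. Markov's inequality gives $x_j^2c_j(t)\le K':=4e^2K$. Hence

$$\mathbb E\min\{D_1,D_2\}^2\le\sum_{j,l}e^{-|j-l|}\,x_jc_j(t)\,x_lc_l(t)\le3\sum_jx_j^2c_j(t)^2.$$

By (B.4),

$$\mathcal E(t)\le C_m\sum_j\Big(\min\{x_j^2c_j^2,\;K'^2x_j^{-2}\}+c_jx_j^2e^{-x_j^2/(32e^2)}\Big).$$

The integral of the $j$-th term over all real $t$ equals $(K'+16e^2)c_j$. For $j<t_0\le t$ this term is $O(x_j^{-2})$, so all $j<t_0$ together contribute $O(1)$. The terms with $j\ge t_0$ are bounded by (B.2). Inserting these estimates in (B.3) and dividing by $m$ proves the proposition. ∎
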